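\documentclass{amsart}
\usepackage{amssymb,amsmath}
\usepackage{hyperref}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{question}{Question}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\Ham}{\operatorname{Ham}}
\newcommand{\inte}{\operatorname{int}}
\newcommand{\supp}{\operatorname{supp}}
\numberwithin{equation}{section}

\begin{document}

\title[A regularity threshold for non-squeezing]{On the regularity threshold for Gromov's non-squeezing theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $H$ be a Hamiltonian whose differential has modulus of continuity $\mu$. If $\mu$ satisfies Osgood's condition, the flow of $H$ obeys Gromov's non-squeezing theorem. We prove that for every other modulus, and in every dimension $2n\geq 4$, there is such a Hamiltonian whose flow carries an arbitrarily large ball into the unit cylinder. The flow is an isotopy of volume-preserving homeomorphisms, and it is the only flow of $H$. More generally, on any symplectic manifold of dimension at least four, the time-one maps of these Hamiltonians uniformly approximate every exact volume-preserving diffeomorphism. In particular, non-squeezing, $C^0$-rigidity and the existence of fixed points on the torus all fail for Hamiltonians which are $C^{1,\alpha}$ for every $\alpha<1$.
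\end{abstract}
\maketitle

\section{Introduction}

Equip $\R^{2n}$ with the form $\omega=\sum dx_i\wedge dy_i$. We write $B^{2n}(\pi R^2)$ for the open ball of radius $R$ and $Z^{2n}(\pi)$ for the cylinder $\{x_1^2+y_1^2<1\}$. The flow of Hamilton's equations
\begin{equation}\label{eq:ham}
\dot x=\partial_yH(t,x,y),\qquad \dot y=-\partial_xH(t,x,y)
\end{equation}
preserves volume. Gromov discovered that it also obeys a law which volume does not detect.

\begin{theorem}[Gromov \cite{Gro85}]\label{thm:gromov}
If the flow of a smooth Hamiltonian carries $B^{2n}(\pi R^2)$ into $Z^{2n}(\pi)$, then $R\leq 1$.
\end{theorem}

By a theorem of Katok \cite{Kat73}, for $n\geq2$ all of the ball except a part of arbitrarily small volume can nevertheless be brought into the cylinder. Sackel, Song, Varolgunes and Zhu \cite{SSVZ24} measured the size of the part that resists, for $n=2$ and $R>1$. They showed that it has lower Minkowski dimension at least $2$, and that a symplectic embedding with Lipschitz constant $L$ leaves a volume of at least $c/L^2$ outside the cylinder. Opshtein and Schlenk \cite{OS24} later proved that removing a $2$-dimensional set suffices for every $R$.

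The Lipschitz estimate shows that the strength of Gromov's theorem depends on the regularity that one imposes. Since the equations \eqref{eq:ham} make classical sense as soon as $H$ is $C^1$, it is natural to ask whether the theorem disappears altogether at some point.

\begin{center}
\fbox{\parbox{0.8\textwidth}{\begin{center}\textbf{Motivating Question:}\\
How regular must a Hamiltonian be for its flow to obey the non-squeezing theorem?
\end{center}}}
\end{center}

Two cheap kinds of failure have to be excluded. A flow that is defined only almost everywhere may tear the ball into pieces, and small pieces fit into any cylinder. An equation with many solutions may have a flow that reflects our choices more than it reflects $H$. We therefore use a demanding definition. Hamiltonians are compactly supported unless we say otherwise.

\begin{definition}\label{def:gen}
Let $(M,\omega)$ be a symplectic manifold and let $H\colon[0,1]\times M\to\R$ be $C^1$. A \emph{flow} of $H$ is a continuous path of homeomorphisms $\phi_t$ with $\phi_0=\mathrm{id}$, every orbit of which solves Hamilton's equations. We say that $H$ \emph{generates} $\phi_t$ if, in addition, each $\phi_t$ preserves volume, and there is a compact set $E$ of measure zero such that for $z\notin E$ the orbit of $z$ is the only solution starting at $z$.
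\end{definition}

In this case $H$ has no other flow. Moreover, by the Arzel\`a--Ascoli theorem, the flows of any smooth $C^1$-approximations of $H$ converge to $\phi_t$ outside $E$.

A \emph{modulus} is a continuous, concave, nondecreasing function $\mu\colon[0,\infty)\to[0,\infty)$ which vanishes exactly at $0$. It is \emph{Osgood} if
$$\int_0^1\frac{dr}{\mu(r)}=\infty.$$
A $C^1$ function is of class $C^{1,\mu}$ if, in local coordinates, all its first derivatives in time and space have a constant multiple of $\mu$ as a modulus of continuity.

\subsection{The squeezing problem}

Our first theorem answers the motivating question.

\begin{theorem}\label{thm:squeeze}
Let $n\geq2$, let $R>1$ and let $\mu$ be a modulus. There is a Hamiltonian of class $C^{1,\mu}$ on $\R^{2n}$ which generates a flow with
$$\phi_1\big(B^{2n}(\pi R^2)\big)\subset Z^{2n}(\pi)$$
if and only if $\mu$ is not Osgood.
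\end{theorem}

Thus non-squeezing holds if $\mu(r)=r\log(1/r)$ near $0$, and it fails if $\mu(r)=r\log^{1+\epsilon}(1/r)$ near $0$. In the second case the Hamiltonian is $C^{1,\alpha}$ for all $\alpha<1$. Time dependence is not the cause of the failure.

\begin{corollary}\label{cor:aut}
Let $n\geq3$ and $R>1$, and suppose that $\mu$ is not Osgood. There is a time-independent $C^{1,\mu}$ function on $\R^{2n}$, not compactly supported, with the following properties. Its Hamiltonian vector field has a unique integral curve through almost every point. It integrates to a continuous action of $\R$ by volume-preserving homeomorphisms, one of which carries $B^{2n}(\pi R^2)$ into $Z^{2n}(\pi)$.
\end{corollary}

\subsection{The approximation problem}

In Gromov's alternative \cite[\S3.4.4]{Gro86}, either symplectic diffeomorphisms are $C^0$-closed among diffeomorphisms, or they approximate essentially all volume-preserving ones. The Eliashberg--Gromov theorem \cite{Eli87,Gro86} says that the first possibility is the true one. We show that the second possibility takes over as soon as Osgood's condition fails.

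A vector field $V$ on $(M^{2n},\omega)$ is \emph{exact} if $\iota_V\omega^n$ has a compactly supported primitive. Let $\G(M)$ be the group of time-one maps of time-dependent exact fields, the primitives being smooth and compactly supported in $[0,1]\times M$. It contains the group $\Ham(M)$ of smooth Hamiltonian diffeomorphisms. For $M=\R^{2n}$, or for $M$ closed with $b_1(M)=0$, it is the identity component of the group of all compactly supported volume-preserving diffeomorphisms.

On the constructive side, our main result is the following.

\begin{theorem}\label{thm:dense}
Let $(M,\omega)$ be a symplectic manifold of dimension at least four, and suppose that $\mu$ is not Osgood. Then every $f\in\G(M)$ is a uniform limit of time-one maps of flows generated by $C^{1,\mu}$ Hamiltonians.

Each of these Hamiltonians can be taken to be $C^\infty$ outside a compact totally disconnected set $\Sigma\subset(0,1)\times M$, in such a way that no orbit starting outside the null set $E$ meets $\Sigma$.
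\end{theorem}

In particular, the homeomorphisms $\phi_t$ are smooth and symplectic on the open set $M\setminus E$, which has full measure. Even so, they obey no $C^0$-closed constraint beyond those obeyed by all of $\G(M)$. Here is one more example.

\begin{corollary}\label{cor:torus}
If $n\geq2$ and $\mu$ is not Osgood, some $C^{1,\mu}$ Hamiltonian on $\R^{2n}/\Z^{2n}$ generates a flow whose time-one map has no fixed point and displaces the Lagrangian torus $\{y=0\}$ from itself.
\end{corollary}

A smooth Hamiltonian diffeomorphism of the torus has at least $2n+1$ fixed points \cite{CZ83}. A uniform limit of such maps has at least one, and Buhovsky, Humili\`ere and Seyfaddini \cite{BHS18} showed that for $n\geq2$ it can have exactly one.

On the obstructive side, three features of the construction are forced.

\begin{theorem}\label{thm:obstruct}
Let $\phi_t$ be a flow of a $C^1$ Hamiltonian $H$ on $M$. Then $\phi_1$ is a uniform limit of elements of $\Ham(M)$ in each of the following cases:
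\begin{enumerate}
\item[(a)] $H$ is $C^{1,\mu}$ for an Osgood modulus $\mu$;
\item[(b)] $H$ is $C^{1,\alpha}$ and the maps $\phi_t^{-1}$ are uniformly $\beta$-H\"older, where $\alpha<1$ and $\alpha+\beta>1$;
\item[(c)] $H$ is smooth outside a countable closed set of times.
\end{enumerate}
\end{theorem}

This theorem is elementary. Part (a) is the familiar consequence of Osgood's uniqueness theorem; compare \cite[Theorem 4.1]{OM07} for $C^{1,1}$ Hamiltonians. The new content of the paper is Theorem \ref{thm:dense}.

Its proof rests on a class of volume-preserving maps, which we call twists. A twist preserves each Lagrangian plane $\{x=\text{const}\}$, and it is in general not symplectic. Because the planes are preserved, a twist splits into a bounded number of layers, each supported on disjoint, arbitrarily thin plates. Because the planes are Lagrangian, a Hamiltonian flow can coil these plates up into sets of arbitrarily small diameter. If $\mu$ is not Osgood, the coiling takes a bounded amount of time, however thin the plates are. A macroscopic violation of Hamilton's equations can thus be traded for microscopic ones, and after infinitely many trades no violation remains. The main difficulty is to make the trades in such a way that the limit is injective and almost every trajectory is unique.

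\begin{remark}
The coiling is a parametrized version of the Peano snake of Alberti, Crippa and Mazzucato \cite{ACM19}, who also constructed Sobolev flows that disconnect sets. Passing through infinitely many scales in finite time is a standard device for the transport equation \cite{Dep03}. Colombo and Kumar \cite{CK26} and Liss, Luan and Tan \cite{LLT26} recently used it with an arbitrary non-Osgood modulus, to prove non-uniqueness for divergence-free fields. Giri and Sorella \cite{GS22} proved non-uniqueness for Sobolev Hamiltonian fields. Those results concern the failure of well-posedness, whereas here the flow is unique and continuous.
\end{remark}

\subsection*{Organization of the paper}
Section \ref{sec:prelim} collects three standard tools, and Section \ref{sec:obstruct} proves Theorem \ref{thm:obstruct}. The coiling is constructed in Section \ref{sec:snake} and applied to twists in Section \ref{sec:twist}. In Section \ref{sec:limit} we pass to the limit and prove the remaining statements above. Section \ref{sec:questions} contains some questions.

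\section{Preliminaries}\label{sec:prelim}

We write $d$ for the uniform distance between compactly supported homeomorphisms, with respect to a fixed Riemannian metric. Composition is continuous for $d$. So is inversion, because
\begin{equation}\label{eq:inv}
d(g^{-1},f^{-1})=d(f^{-1}f,f^{-1}g).
\end{equation}

\subsection{Slow Hamiltonians}

Replacing $\mu$ by $\min(\mu,1)$, we assume that $\mu\leq1$. Put $\kappa(r)=r/\mu(r)$. This function is nondecreasing by concavity, and $\kappa(r)\geq r$. Since $\int_{\ell/5}^{\ell}dr/\mu(r)\geq\frac45\kappa(\ell)$, we have
\begin{equation}\label{eq:sum}
\sum_{j\geq0}\kappa(5^{-j}\lambda)\leq\frac54\int_0^\lambda\frac{dr}{\mu(r)}.
\end{equation}

A function $K\in C_c^\infty(\R\times\R^{2n})$ is \emph{slow} if its space-time gradient satisfies $|\nabla K(p)-\nabla K(q)|\leq\mu(|p-q|)$ for all $p,q$. For $A\geq1$ and $\ell>0$, a \emph{pulse of size $(A,\ell)$} is a Hamiltonian $G\in C_c^\infty((0,1)\times\R^{2n})$ such that
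$$|\partial_t^k\partial_z^\gamma G|\leq A\ell^{2-|\gamma|}\qquad\text{for }k+|\gamma|\leq2.$$
Every element of $\Ham(U)$, for $U\subset\R^{2n}$ open, is the time-one map of a pulse supported in $U$, of size $(A,1)$ for some $A$. The inverse map comes from the \emph{reversed} pulse $-G(1-t,z)$, which has the same size.

\begin{lemma}\label{lem:slow}
Let $G$ be a pulse of size $(A,\ell)$, and put $s=c_nA\kappa(\ell)$, where $c_n=4n+2$. Then $K(t,z)=s^{-1}G(t/s,z)$ is slow.
\end{lemma}
\begin{proof}
Since $s\geq\ell$, the first partial derivatives of $K$ are bounded by $A\ell/s$, and the second ones by $A/s$. Hence
$$|\nabla K(p)-\nabla K(q)|\leq\frac{c_nA}{s}\min(\ell,|p-q|)=\frac{\mu(\ell)}{\ell}\min(\ell,|p-q|)\leq\mu(|p-q|).\qedhere$$
\end{proof}

\subsection{Exact vector fields}

For an open set $U\subset\R^{2n}$, a function $F\in C_c^\infty(U)$ and vectors $e,e'$, put
$$V(F,e\wedge e')=(\partial_{e'}F)\,e-(\partial_eF)\,e',$$
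and extend this linearly to all constant bivectors. The exact fields on $U$ are the finite sums of such fields. The Hamiltonian vector field of $F$ is $X_F=V(F,\Pi)$, where $\Pi=\sum\partial_{x_i}\wedge\partial_{y_i}$.

\begin{lemma}[Product formula]\label{lem:trotter}
Let $\psi_t$, $0\leq t\leq1$, be the flow of a smooth compactly supported field $V_t$. Let $\mathcal V$ be a family of smooth compactly supported fields, closed under multiplication by real numbers, whose span has every $V_t$ in its $C^0$-closure. For each $\delta>0$ there are time-one maps $v_1,\dots,v_N$ of members of $\mathcal V$, and times $t_i$ with $t_N=1$, such that
$$d\big((v_i\cdots v_1)^{\pm1},\psi_{t_i}^{\pm1}\big)<\delta\qquad\text{for all }i.$$
\end{lemma}
\begin{proof}
By Gronwall's inequality we may replace $V_t$ by a field which is piecewise constant in $t$ and takes values in the span of $\mathcal V$. On each interval of constancy, apply the Lie product formula, which converges uniformly in time. The statement about inverses follows from \eqref{eq:inv}.
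\end{proof}

We will also use that a smooth compactly supported function on a product of two open boxes is a $C^1$-limit of finite sums of products of such functions on the two factors.

\subsection{Arcs in a square}

Let $D=[-\frac12,\frac12]^2$ and $I=[-\frac12,\frac12]\times\{0\}$. A \emph{bisector} is a germ $\sigma$ along $I$ of a symplectic embedding into $\R^2$, such that the arc $\sigma(I)$ is properly embedded in $D$, meets $\partial D$ transversally away from the corners, and divides $D$ into two parts of equal area.

\begin{lemma}\label{lem:arc}
If two bisectors $\sigma,\sigma'$ agree near the endpoints of $I$, then $g\sigma=\sigma'$ for some $g\in\Ham(\inte D)$.
\end{lemma}
\begin{proof}
The two arcs are isotopic relative to their ends. By uniqueness of tubular neighbourhoods, there is a diffeomorphism $g_0$, compactly supported in $\inte D$, with $g_0\sigma=\sigma'$ near $I$. The form $g_0^*\omega-\omega$ is compactly supported in the two open discs $\inte D\setminus\sigma(I)$, and its integral over each is zero. Moser's theorem \cite{Mos65} gives $g_1$, compactly supported in these discs, such that $g=g_0g_1$ preserves $\omega$. By the theorems of Smale \cite{Sma59} and Moser, every compactly supported symplectomorphism of an open disc is Hamiltonian.
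\end{proof}

\section{Obstructions to squeezing}\label{sec:obstruct}

\begin{proof}[Proof of Theorem \ref{thm:obstruct}]
Suppose first that the solution starting at each point at time $0$ is unique. Let $H_j\to H$ in $C^1$, where the $H_j$ are smooth and have a common compact support, and let $z_j\to z$. By the Arzel\`a--Ascoli theorem and uniqueness, the $H_j$-orbits of $z_j$ converge to the orbit of $z$. So the time-one maps of the $H_j$ converge uniformly to $\phi_1$.

In case (a), uniqueness is Osgood's theorem \cite{Osg98}.

In case (b), let $z(t)$ be any solution and put $\zeta(t)=\phi_t^{-1}(z(t))$. Fix $t$. The solutions $s\mapsto z(t+s)$ and $s\mapsto\phi_{t+s}(\zeta(t))$ agree at $s=0$. Their maximal distance $m(s)$ on a short interval $[0,s]$ therefore satisfies $m(s)\leq Cs\,m(s)^\alpha$, so $m(s)\leq(Cs)^{1/(1-\alpha)}$. Applying $\phi_{t+s}^{-1}$, we find that the distance from $\zeta(t+s)$ to $\zeta(t)$ is $O(s^{\beta/(1-\alpha)})$, uniformly in $t$. The exponent exceeds $1$, so $\zeta$ is constant. This is the required uniqueness.

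In case (c), consider the continuous function $\delta(t)=\inf_{g\in\Ham(M)}d(\phi_t^{-1},g)$. On an interval where $H$ is smooth, $\phi_t^{-1}$ changes by right multiplication with elements of $\Ham(M)$, so $\delta$ is constant there. Thus $\delta$ takes countably many values, and hence $\delta(1)=\delta(0)=0$. Now use \eqref{eq:inv}.
\end{proof}

\section{Coiling up Lagrangian plates}\label{sec:snake}

Let $Q=[-1,1]^{2n}$, and write points of $\R^{2n}$ as $(x,y)\in\R^n\times\R^n$. The next proposition turns plates of thickness $25^{-J}$ into sets of size $5^{-J}$, with only finitely many possible shapes.

\begin{proposition}\label{prop:snake}
There exist
\begin{itemize}
\item constants $h\in(0,\frac12)$ and $A_0\geq1$,
\item a finite set $\mathcal F$ of symplectic embeddings into $\R^{2n}$ of the closure of the box $P=(-1,1)^n\times(-h,h)^n$, and
\item pulses $G_j$ of size $(A_0,5^{-j})$, $j\geq0$, supported in $\inte Q$,
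\end{itemize}
with the following property. Let $\Psi_J$ be the map obtained by running $G_0,\dots,G_{J-1}$ in this order. For every $J$ and every $a\in\Z^n$ with $|a|_\infty+1<25^J/2$, there are $c_a\in\R^{2n}$ and $\varsigma_a\in\mathcal F$ such that
\begin{equation}\label{eq:snake}
\Psi_J\big(25^{-J}(a+X),y\big)=c_a+5^{-J}\varsigma_a(X,y)\qquad\text{for }(X,y)\in P.
\end{equation}
\end{proposition}

\begin{proof}
We first work in the plane.

\emph{Step 1: Tiles and chains.} For $\tau\in\{-1,0,1\}$, let $R_\tau$ be the rotation by $\tau\pi/2$. Choose a bisector $\sigma_\tau$ which equals the identity near $(-\frac12,0)$ and equals $R_\tau$ near $(\frac12,0)$, taking $\sigma_0=\mathrm{id}$. To obtain $\sigma_{\pm1}$, draw a bisecting arc with these ends and thicken it to an orientation-preserving embedding with the prescribed germs at the ends. Then reparametrize $y$ on each vertical line, keeping $y=0$ fixed, so that the Jacobian becomes $1$.

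Divide $D$ into $25^j$ squares of side $5^{-j}$. A \emph{chain} is a numbering $D_a$ of these squares by the integers $|a|<25^j/2$ in which consecutive squares share a side, together with an entry side of the first square and an exit side of the last, both in $\partial D$. Each $D_a$ then has an entry side and an exit side, which we require to be different. We call their midpoints \emph{junctions}. Let $S_a\colon D\to D_a$ be the orientation-preserving similarity taking the left side to the entry side. Define the \emph{type} $\tau_a$ by requiring that $S_aR_{\tau_a}$ take the right side to the exit side. The chain determines the germ along $I$ given by
\begin{equation}\label{eq:chain}
(x,y)\mapsto S_a\sigma_{\tau_a}(25^jx-a,y)\qquad\text{for }|25^jx-a|\leq\tfrac12.
\end{equation}
Consecutive formulas agree near the junctions, and each preserves area. The resulting arc leaves half of every $D_a$ on its left. So \eqref{eq:chain} is a bisector.

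\emph{Step 2: Subdividing a tile.} Consider the two chains that enter $D$ from the left and visit the squares in the following orders:
$$
\begin{array}{|c|c|c|c|c|}\hline
3&4&15&16&17\\\hline
2&5&14&19&18\\\hline
1&6&13&20&25\\\hline
8&7&12&21&24\\\hline
9&10&11&22&23\\\hline
\end{array}
\qquad\qquad
\begin{array}{|c|c|c|c|c|}\hline
3&4&25&22&21\\\hline
2&5&24&23&20\\\hline
1&6&17&18&19\\\hline
8&7&16&15&14\\\hline
9&10&11&12&13\\\hline
\end{array}
$$
The first exits on the right and is the \emph{pattern} of type $0$. The second exits at the top and is the pattern of type $1$. Its reflection in the $x$-axis is the pattern of type $-1$. Let $\sigma'_\tau$ be the bisector determined by the pattern of type $\tau$. Near each endpoint of $I$, it is $\sigma_\tau$ precomposed with the map $\operatorname{diag}(5,1/5)$ centred at that endpoint.

Let $\nu$ be the time-one map of the Hamiltonian $(\log5)\,xy\,\rho(x,y)$, where $\rho$ is supported in the disc of radius $\frac1{10}$ and equals $1$ near $0$. The map $\nu$ equals $\operatorname{diag}(5,1/5)$ near $0$, and it preserves the half-planes $\{\pm x\geq0\}$. Let $\nu_\tau$ consist of one copy of $\nu$ at each end of $\sigma_\tau(I)$, with the $x$-axis pointing along the arc. Then $\nu_\tau$ preserves $D$. Hence $\nu_\tau\sigma_\tau$ is a bisector, and it agrees with $\sigma'_\tau$ near the endpoints. Lemma \ref{lem:arc} gives $g_\tau\in\Ham(\inte D)$ with
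\begin{equation}\label{eq:subst}
g_\tau\nu_\tau\sigma_\tau=\sigma'_\tau.
\end{equation}
Fix $h$ so small that, for all three types, \eqref{eq:subst} holds on $[-\frac12,\frac12]\times[-h,h]$ and $\sigma_\tau$ maps this rectangle into $D$.

\emph{Step 3: Iteration.} The chain of level $0$ is $D$ itself, with type $0$. The chain of level $j+1$ arises from that of level $j$ by replacing each $D_a$ with the image under $S_a$ of the pattern of type $\tau_a$.

Define a planar pulse $G'_j$ as follows. During the first half of the time, it performs a copy of $\nu$, scaled by $5^{-j}$ and directed along the chain, at every junction of level $j$. These copies have disjoint supports, and on $D_a$ they act as $S_a\nu_{\tau_a}S_a^{-1}$. During the second half, it performs $S_ag_{\tau_a}S_a^{-1}$ in every $D_a$. At each time $G'_j$ is a disjointly supported sum of rescaled copies of four fixed Hamiltonians. So it has size $(A,5^{-j})$ with $A$ independent of $j$, and it is supported in $[-\frac35,\frac35]^2$.

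By \eqref{eq:subst} and induction, running $G'_0,\dots,G'_{J-1}$ produces on $[-\frac12,\frac12]\times[-h,h]$ the map \eqref{eq:chain} of the chain of level $J$. This has the form \eqref{eq:snake}, where $c_a$ is the centre of $D_a$. The embedding $\varsigma_a$ is determined by $\tau_{a-1},\tau_a,\tau_{a+1}$ and the rotational part of $S_a$, so there are finitely many possibilities.

\emph{Step 4: Products.} Choose $\chi\in C_c^\infty(\inte Q)$ equal to $1$ near $[-\frac35,\frac35]^{2n}$, and put
$$G_j(t,x,y)=\chi(x,y)\sum_{i=1}^nG'_j(t,x_i,y_i).$$
These pulses have size $(A_0,5^{-j})$ with $A_0$ independent of $j$. On the invariant cube $[-\frac35,\frac35]^{2n}$ their flows are the products of the planar flows. This gives \eqref{eq:snake}.
\end{proof}

\section{Trading a twist for smaller ones}\label{sec:twist}

In this section $n\geq2$ and $\mu$ is not Osgood.

\subsection{Twists and words}

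Given $\xi\in C_c^\infty((-h,h)^n)$, let $w^s$ be the flow on $\R^n$ of the field $W=(\partial_{y_2}\xi)\partial_{y_1}-(\partial_{y_1}\xi)\partial_{y_2}$. For $\theta\in C_c^\infty(\R^n)$ put
$$T_\theta(x,y)=\big(x,w^{\theta(x)}(y)\big).$$
This is the time-one map of the exact field $\theta(x)W(y)=V(\theta\xi,\partial_{y_1}\wedge\partial_{y_2})$. For fixed $\xi$ we have $T_{\theta+\theta'}=T_\theta T_{\theta'}$.

A \emph{twist of scale $\lambda$} consists of one such map $T_\theta$, with $\supp\theta\subset(-\frac12,\frac12)^n$, and finitely many disjoint closed cubes $c+\lambda Q$. It acts by $c+\lambda z\mapsto c+\lambda T_\theta(z)$ on each of its cubes, and as the identity elsewhere.

A \emph{word} in an open set $U$ is a finite sequence of \emph{letters}. Each letter is either a pulse of specified size supported in $U$, or a twist whose cubes lie in $U$. If $u_1,\dots,u_N$ are the corresponding diffeomorphisms, the \emph{product} of the word is $u_N\cdots u_1$.

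\begin{definition}
The \emph{shadows} of a word are the sets $(u_{i-1}\cdots u_1)^{-1}(Q')$, where the $i$-th letter is a twist and $Q'$ is one of its cubes. The word is \emph{$\epsilon$-fine} if each shadow has diameter less than $\epsilon$, and the union of all shadows has volume less than $\epsilon$.
\end{definition}

The diameter condition will give injectivity in the limit, and the volume condition will give uniqueness.

The \emph{duration} of a pulse of size $(A,\ell)$ is $c_nA\kappa(\ell)$. We declare the duration of a twist of scale $\lambda$ to be
$$\Delta(\lambda)=3c_nA_0\sum_{j\geq0}\kappa(5^{-j}\lambda),$$
regardless of $\theta$, $\xi$ and the number of cubes. By \eqref{eq:sum}, $\Delta(\lambda)$ is finite and tends to $0$ with $\lambda$. This is the only use that we make of the failure of Osgood's condition. Note also that
\begin{equation}\label{eq:diam}
\kappa(\lambda)\leq\Delta(\lambda),\qquad \operatorname{diam}(\lambda Q)\leq\Delta(\lambda).
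\end{equation}

Words can be \emph{copied}. Given a word in $U$ and finitely many disjoint sets $c+\lambda U$, we perform the rescaled word on all of them at once, replacing a pulse $G$ by $\sum_c\lambda^2G(t,(z-c)/\lambda)$. The number of letters does not change. A size $(A,\ell)$ becomes $(A,\lambda\ell)$, and a scale $\lambda'$ becomes $\lambda\lambda'$.

\subsection{Approximation without a time limit}

The first lemma is a form of Katok's theorem in which the exceptional part is kept under uniform control. It uses the product Hamiltonians familiar from symplectic folding.

\begin{lemma}\label{lem:katok}
Let $U\subset\R^{2n}$ be bounded and open, $f\in\G(U)$ and $\epsilon>0$. There are $g\in\Ham(U)$, an open set $U'\subset U$ with $\Vol U'<\epsilon$, and $\psi\in\G(U')$ such that $d(g\psi,f)<\epsilon$.
\end{lemma}
\begin{proof}
The set of maps $f$ for which this holds for every $\epsilon$ is closed under uniform limits. It is also closed under composition, since
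$$g_1\psi_1g_2\psi_2=(g_1g_2)\,(g_2^{-1}\psi_1g_2)\,\psi_2$$
and $g_2$ preserves volume.

The bivectors $e\wedge e'$ with $\omega(e,e')=1$ span $\Lambda^2\R^{2n}$. For such a pair, choose linear Darboux coordinates $(z_1,z')\in\R^2\times\R^{2n-2}$ with $e=\partial_{x_1}$ and $e'=\partial_{y_1}$. After a partition of unity, $V(F,e\wedge e')$ is a $C^0$-limit of sums of fields $\theta(z')X_K(z_1)$ with $\supp K\times\supp\theta\subset U$. By Lemma \ref{lem:trotter}, it suffices to treat their time-one maps
$$f_\theta(z_1,z')=\big(\phi_K^{\theta(z')}(z_1),z'\big),$$
where $\phi^s_K$ is the Hamiltonian flow of $K$.

Take a grid in $\R^{2n-2}$ whose cells have diameter less than $\epsilon$. Let $\rho$ be a smooth function which vanishes near the walls of the grid and equals $1$ outside a thin neighbourhood of them, and put $\chi=\rho\theta$. If the neighbourhood is thin enough, then $\psi=f_{\theta-\chi}$ lies in $\G(U')$ for an open set $U'\subset U$ of volume less than $\epsilon$. Let $g$ be the time-one map of the Hamiltonian $K(z_1)\chi(z')$. Both factors are conserved by its flow, so
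$$g\psi(z_1,z')=\big(\phi_K^{\theta(z')}(z_1),\phi_\chi^{K(z_1)}(z')\big).$$
The flow of $\chi$ preserves each cell. Hence $d(g\psi,f_\theta)<\epsilon$.
\end{proof}

\begin{lemma}\label{lem:soft}
Let $U\subset\R^{2n}$ be bounded and open, $f\in\G(U)$ and $\epsilon>0$. There is an $\epsilon$-fine word in $U$ whose product is $\epsilon$-close to $f$.
\end{lemma}
\begin{proof}
Take $g,U',\psi$ from Lemma \ref{lem:katok}, and an exact isotopy $\psi_t$ in $U'$ ending at $\psi$. Choose $r>0$ so that every $\psi_t^{-1}$ takes balls of radius $r$ to sets of diameter less than $\epsilon/2$.

Let $\mathcal V$ consist of fields of two kinds. The first are the fields $X_F$ with $F\in C_c^\infty(U')$. The second are the images of the fields $\theta(x)W(y)$, with $\supp\theta\subset(-\frac12,\frac12)^n$, under maps $z\mapsto c+\lambda\Omega z$. Here $\Omega$ is unitary, $2\sqrt{2n}\,\lambda<r$, and the ball $B'$ of radius $2\sqrt{2n}\,\lambda$ about $c$ lies in $U'$.

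The space $\Lambda^2\R^{2n}$ is spanned by $\Pi$ together with the bivectors
$$\partial_{x_i}\wedge\partial_{x_j},\quad \partial_{y_i}\wedge\partial_{y_j},\quad \partial_{x_i}\wedge\partial_{y_j},\quad(\partial_{x_i}+\partial_{x_j})\wedge(\partial_{y_i}-\partial_{y_j})\qquad(i\neq j).$$
Each of the latter spans an isotropic plane, so it is a multiple of $\Omega\partial_{y_1}\wedge\Omega\partial_{y_2}$ for a unitary $\Omega$. A partition of unity and approximation by sums of products $\theta\xi$ now show that the span of $\mathcal V$ is $C^0$-dense in the exact fields on $U'$. Apply Lemma \ref{lem:trotter} to $\psi_t$, with a small $\delta<\epsilon/4$.

A factor $v_i$ of the second kind equals $\hat\Omega T\hat\Omega^{-1}$. Here $T$ is a twist with the single cube $c+\lambda Q$, and $\hat\Omega\in\Ham(B')$ agrees on this cube with the rotation $\Omega$ about $c$. So $gv_N\cdots v_1$ is the product of a word, and it is $\epsilon$-close to $f$ if $\delta$ is small. Each shadow lies in a set $(v_{i-1}\cdots v_1)^{-1}(B')$. This set is contained in $U'$ and has diameter less than $\epsilon/2+2\delta$.
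\end{proof}

\subsection{Approximation with a time limit}

Lemma \ref{lem:soft} gives no bound on the duration of the word. The key point is that for a twist there is a bound which does not depend on $\epsilon$.

\begin{proposition}\label{prop:key}
Let $T$ be a twist of scale $\lambda$, and let $\epsilon>0$. In the union of the interiors of the cubes of $T$ there is an $\epsilon$-fine word such that:
\begin{enumerate}
\item its product is $\epsilon$-close to $T$;
\item the total duration of its letters is less than $\Delta(\lambda)$;
\item the total duration of its twists is less than $\epsilon$.
\end{enumerate}
\end{proposition}

\begin{proof}
We construct a word in $\inte Q$ approximating the model $T_\theta$, and then copy it to the cubes of $T$. Copying multiplies distances and volumes by constants that depend only on $T$. So it is enough to make the errors in $Q$ arbitrarily small, and to check (2) and (3) after copying. There are three parameters $\eta,\delta,J$, which are chosen in this order.

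\emph{Step 1: Layers.} Fix $0\leq b\in C_c^\infty((-1,1)^n)$ with $\sum_{a\in\Z^n}b(X-a)=1$. Let $s_a$ be a point of $\eta\Z$ nearest to $\theta(25^{-J}a)$, and put
$$\tilde\theta(x)=\sum_as_a\,b(25^Jx-a),\qquad \mathcal A=\{a\mid s_a\neq0\}.$$
Then $\#\mathcal A\leq25^{nJ}$. For large $J$, formula \eqref{eq:snake} applies to every $a\in\mathcal A$, and $|\tilde\theta-\theta|\leq\eta$. In particular,
\begin{equation}\label{eq:eta}
d(T_{\tilde\theta},T_\theta)\leq\eta\sup|W|.
\end{equation}

Sort $\mathcal A$ into classes $\mathcal A_1,\dots,\mathcal A_m$, some possibly empty, according to the value of the triple $(a\bmod2,\,s_a,\,\varsigma_a)$. The number $m$ of possible triples does not depend on $J$.

We now use the coordinates $(X,y)$, where $X=25^Jx$. The plates $(a,0)+P$ with $a\in\mathcal A_i$ are disjoint. Let $F_i$ act on each of them as the translate of $T_{s_ab}$, and as the identity elsewhere. Then
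$$T_{\tilde\theta}=F_m\cdots F_1.$$
In these coordinates each $F_i$ is $L$-bi-Lipschitz, with $L\geq1$ independent of $J$.

\emph{Step 2: The word.} For each of the finitely many possible pairs $(s,\varsigma)$, apply Lemma \ref{lem:soft} to $\varsigma T_{sb}\varsigma^{-1}\in\G(\varsigma(P))$. We call the result a \emph{model word}. The map $\varsigma^{-1}$ is uniformly continuous and preserves volume. So we can arrange that, when read in $P$ through $\varsigma$, the model word has product $\delta$-close to $T_{sb}$, its shadows have diameter less than $\delta$, and their union has volume less than $\delta$. The model words do not depend on $J$.

By \eqref{eq:snake}, the sets $c_a+5^{-J}\varsigma_a(P)$ with $a\in\mathcal A_i$ are the images under $\Psi_J$ of disjoint plates. Copy the appropriate model word to these sets, and call the resulting word $\mathbf w_i$. Our word is
$$G_0,\dots,G_{J-1},\quad\mathbf w_1,\dots,\mathbf w_m,\quad\bar G_{J-1},\dots,\bar G_0,$$
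where a bar denotes the reversed pulse. Its product is $F'_m\cdots F'_1$, where $F'_i$ is defined by requiring that $\Psi_JF_i'\Psi_J^{-1}$ be the product of $\mathbf w_i$.

\emph{Step 3: Errors.} In the coordinates $(X,y)$ we have $d(F'_i,F_i)\leq\delta$. Telescoping and \eqref{eq:inv} give, for all $i$,
$$d\big((F'_i\cdots F'_1)^{\pm1},(F_i\cdots F_1)^{\pm1}\big)\leq mL^{2m}\delta.$$
A shadow coming from $\mathbf w_i$ has the form $(F'_{i-1}\cdots F'_1)^{-1}(S)$, where $S$ is a translate of a model shadow read in $P$. Its diameter is therefore at most $3mL^{2m}\delta$.

Returning to the coordinates $(x,y)$ does not increase distances, and it multiplies volumes by $25^{-nJ}$. All our maps preserve volume, so the union of the shadows has volume at most $\#\mathcal A\cdot25^{-nJ}\delta\leq\delta$. Together with \eqref{eq:eta}, this shows that choosing $\eta$ and then $\delta$ small gives fineness and (1), for all large $J$.

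\emph{Step 4: Durations.} After copying to the cubes of $T$, the pulses $G_j$ and $\bar G_j$ have total duration
$$2c_nA_0\sum_{j<J}\kappa(5^{-j}\lambda)\leq\tfrac23\Delta(\lambda).$$
The number of other letters is bounded independently of $J$. Each of them is a copy, scaled by $5^{-J}\lambda$, of a letter from a fixed finite list. Their total duration therefore tends to $0$ as $J\to\infty$. Taking $J$ large gives (2) and (3).
\end{proof}

\section{Squeezing below the Osgood threshold}\label{sec:limit}

\subsection{Proof of Theorem \ref{thm:dense}}

\emph{Step 1: Reduction to a chart.} Applying a partition of unity to the primitive, we write any exact field on $M$ as a sum of exact fields on relatively compact Darboux balls. By Lemma \ref{lem:trotter}, $f$ is a uniform limit of products of elements of groups $\G(U)$, with $U$ such a ball. The properties required of the Hamiltonian and its flow persist under concatenation. They also persist under linear rescaling of time, since $\mu(Cr)\leq C\mu(r)$ for $C\geq1$.

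We may therefore assume that $f\in\G(U)$ with $U\subset\R^{2n}$ bounded, and work on a time interval $[0,t_*]$ of any length. Fix $0<\epsilon\leq1$.

\emph{Step 2: Schedules.} To \emph{schedule} a word is to assign to its letters, in order, disjoint closed intervals in $(0,t_*)$ whose lengths are their durations. We call these intervals \emph{slots}. In the slot of a pulse we run the slow Hamiltonian of Lemma \ref{lem:slow}. In the slot of a twist we run the twists with models $T_{s\theta}$, where $s$ increases linearly from $0$ to $1$. Between the slots nothing moves. A scheduled word determines:
\begin{itemize}
\item a continuous path of volume-preserving diffeomorphisms;
\item a smooth Hamiltonian, namely the sum of the slow Hamiltonians;
\item a compact subset of $(0,t_*)\times U$, namely the union of all products of a twist slot with one of the cubes of its twist;
\item a compact subset of $U$, namely the union of the shadows.
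\end{itemize}
For the $k$-th word below, we denote these by $\phi^k_t$, $H^k$, $\Sigma_k$ and $E_k$. The $\phi^k_t$-orbit of $z$ meets $\Sigma_k$ exactly when $z\in E_k$.

\emph{Step 3: The iteration.} The $0$-th word is given by Lemma \ref{lem:soft}, and its product is $\epsilon$-close to $f$. Choose $t_*$ large enough to schedule it.

To obtain the $k$-th word from the previous one, replace each twist by the word of Proposition \ref{prop:key}, with a small parameter $\epsilon_k$. By part (2) of that proposition, the replacement can be scheduled inside the slot of the twist. The pulses already present keep their slots. If $\epsilon_k$ is small enough, then:
\begin{enumerate}
\item[(i)] $d\big((\phi^k_t)^{\pm1},(\phi^{k-1}_t)^{\pm1}\big)\leq2^{-k}\epsilon$ unless $t$ is interior to a twist slot of stage $k-1$;
\item[(ii)] the twist slots of stage $k$ have total length less than $2^{-k}$;
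\item[(iii)] the $k$-th word is $2^{-k}$-fine.
\end{enumerate}
Indeed, only finitely many letters are replaced. So (i) follows from the continuity of composition and inversion, and (ii) from part (3) of the proposition. For (iii), each new shadow is $(\phi^k_{t_0})^{-1}(S)$, where $t_0$ is the start of an old twist slot and $S$ is a shadow of the replacement. The map $(\phi^k_{t_0})^{-1}$ preserves volume, and as $\epsilon_k\to0$ it tends uniformly to the uniformly continuous map $(\phi^{k-1}_{t_0})^{-1}$. This gives (iii).

\emph{Step 4: Convergence of the isotopies.} Let $k\geq1$, and let $t$ lie in a twist slot of stage $k$ that starts at $t_0$. Then
$$\phi^k_t=u\,\phi^k_{t_0},\qquad\phi^{k+1}_t=u'\phi^{k+1}_{t_0},$$
where $u$ and $u'$ preserve each cube of the twist and fix all other points. By \eqref{eq:diam} and (ii), these cubes have diameter less than $2^{-k}$. By (iii), so do their preimages under $\phi^k_{t_0}$. Using (i) at the time $t_0$, we obtain
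\begin{align*}
d(\phi^{k+1}_t,\phi^k_t)&\leq3\cdot2^{-k},\\
d\big((\phi^{k+1}_t)^{-1},(\phi^k_t)^{-1}\big)&\leq2^{-k}+d\big((\phi^k_{t_0})^{-1}u'^{-1},(\phi^k_{t_0})^{-1}u^{-1}\big)\leq2\cdot2^{-k}.
\end{align*}
At all other times (i) applies directly. So $\phi^k_t$ and $(\phi^k_t)^{-1}$ converge uniformly in space and time. The limit $\phi_t$ is a continuous path of volume-preserving homeomorphisms, and $d(\phi_{t_*},f)\leq2\epsilon$ by (i).

\emph{Step 5: Convergence of the Hamiltonians.} A slow Hamiltonian $K$ supported in the slot $[t_0,t_1]$ satisfies
$$|\nabla K(t,z)|\leq\mu\big(\min(t-t_0,t_1-t)\big)\qquad\text{for }t\in[t_0,t_1].$$
Each $H^k$ is a sum of slow Hamiltonians with disjoint slots. Hence
$$|\nabla H^k(p)-\nabla H^k(q)|\leq2\mu(|p-q|)\qquad\text{for all }p,q.$$
For $l>k\geq1$, the difference $H^l-H^k$ is supported in $\Sigma_k$, and by (ii) its gradient is bounded by $\mu(2^{-k})$. So $H^k$ converges in $C^1$ to a function $H$ of class $C^{1,\mu}$, compactly supported in $(0,t_*)\times U$. Moreover $H=H^k$ outside $\Sigma_k$.

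Outside the twist slots, the orbits of $\phi^k_t$ solve Hamilton's equations for $H^k$. In a twist slot $H^k$ vanishes, and no point moves further than the diameter of a cube. Thus, by \eqref{eq:diam} and (ii),
$$\Big|\phi^k_t(z)-z-\int_0^tX_{H^k}\big(s,\phi^k_s(z)\big)\,ds\Big|\leq2^{-k}.$$
Letting $k\to\infty$, we see that every orbit of $\phi_t$ solves Hamilton's equations for $H$.

\emph{Step 6: Uniqueness.} The compact sets $\Sigma_k$ decrease, and their components have diameter at most $2^{1-k}$ for $k\geq1$. So $\Sigma=\bigcap\Sigma_k$ is compact and totally disconnected, and $H$ is smooth outside it.

The set $E=\bigcap E_k$ is compact, and it has measure zero by (iii). If $z\notin E_k$, then the $\phi^k_t$-orbit of $z$ misses $\Sigma_k$, so no later stage changes it. It is therefore the $\phi_t$-orbit of $z$, and it stays in an open set on which $H$ is smooth. Hence it is the only solution starting at $z$. Thus $H$ generates $\phi_t$, and the proof is complete.\qed

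\subsection{Consequences}

\begin{proof}[Proof of Theorem \ref{thm:squeeze}]
Suppose that $\mu$ is Osgood and that such a Hamiltonian exists. For $1<R'<R$, the map $\phi_1$ sends the closed ball of radius $R'$ to a compact subset of the cylinder. By Theorem \ref{thm:obstruct}(a), so does some smooth Hamiltonian diffeomorphism. This contradicts Theorem \ref{thm:gromov}.

Suppose that $\mu$ is not Osgood. The linear field
$$V(-x_1x_2,\partial_{x_1}\wedge\partial_{x_2})+V(-y_1y_2,\partial_{y_1}\wedge\partial_{y_2})$$
contracts the $(x_1,y_1)$-plane exponentially. Cutting off the two functions far away and flowing for a long enough time, we obtain $f\in\G(\R^{2n})$ that maps the closed ball of radius $R$ into $Z^{2n}(\pi)$. Every map close enough to $f$ does the same, so Theorem \ref{thm:dense} applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:aut}]
Let $H,\phi_t,E$ be the squeezing data just constructed on $\R^{2n-2}$. Shift the time interval to $[R,R+1]$, and extend $H$ by zero and $\phi_t$ by constants to all $t\in\R$. Put
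$$\hat H(z,x_n,y_n)=y_n+H(x_n,z).$$
Since $H$ is $C^1$, its derivative along any solution of \eqref{eq:ham} is $\partial_tH$. So, writing $z_t=\phi_{x_n+t}\phi_{x_n}^{-1}(z)$, the curves
$$t\mapsto\big(z_t,\ x_n+t,\ y_n+H(x_n,z)-H(x_n+t,z_t)\big)$$
are integral curves of $X_{\hat H}$. They define a continuous action of $\R$, which preserves volume by Fubini's theorem. If $z\notin\phi_{x_n}(E)$, the curve stays where $\hat H$ is smooth, so it is unique. Finally, for a point of the ball and $t=2R+1$ we have $z_t=\phi_{R+1}(z)\in Z^{2n-2}(\pi)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:torus}]
The field $\cos(2\pi x_1)\partial_{y_1}+\sin(2\pi x_1)\partial_{y_2}$ on the torus is divergence-free with mean zero, hence exact. Its time-$\frac14$ map moves the $y$-coordinate of every point by the distance $\frac14$. No map close to it fixes the $y$-coordinate of any point. Now apply Theorem \ref{thm:dense}.
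\end{proof}

\section{Further questions}\label{sec:questions}

\subsection{The size of the exceptional set}
In Theorem \ref{thm:squeeze} with $n=2$, our map $\phi_1$ embeds $B^4(\pi R^2)\setminus E$ smoothly and symplectically in the cylinder. By \cite{SSVZ24}, the set $E$ has lower Minkowski dimension at least $2$. Our construction shows only that it has measure zero.

\begin{question}
Can $E$ have dimension $2$?
\end{question}

\subsection{Sobolev Hamiltonians}
We make no claim about the integrability of the second derivatives of $H$.

\begin{question}
Let $p<\infty$. Can a Hamiltonian which is bounded in $W^{2,p}$, uniformly in time, generate a squeezing flow in the sense of Definition \ref{def:gen}?
\end{question}

\subsection{Regularity of the flow}
Theorem \ref{thm:obstruct}(b) allows regularity of the flow to compensate for a lack of regularity of the Hamiltonian.

\begin{question}
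For which $\alpha$ and $\beta$ with $\alpha+\beta\leq1$ does some $C^{1,\alpha}$ Hamiltonian generate a squeezing flow such that $\phi_t$ and $\phi_t^{-1}$ are uniformly $\beta$-H\"older?
\end{question}

\begin{thebibliography}{SSVZ24}

\bibitem[ACM19]{ACM19} G. Alberti, G. Crippa and A. L. Mazzucato, \emph{Exponential self-similar mixing by incompressible flows}, J. Amer. Math. Soc. \textbf{32} (2019), 445--490.

\bibitem[BHS18]{BHS18} L. Buhovsky, V. Humili\`ere and S. Seyfaddini, \emph{A $C^0$ counterexample to the Arnold conjecture}, Invent. Math. \textbf{213} (2018), 759--809.

\bibitem[CK26]{CK26} R. Colombo and A. Kumar, \emph{Sharpness of the Osgood criterion for the continuity equation with divergence-free vector fields}, arXiv:2601.12096.

\bibitem[CZ83]{CZ83} C. Conley and E. Zehnder, \emph{The Birkhoff--Lewis fixed point theorem and a conjecture of V. I. Arnold}, Invent. Math. \textbf{73} (1983), 33--49.

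\bibitem[Dep03]{Dep03} N. Depauw, \emph{Non unicit\'e des solutions born\'ees pour un champ de vecteurs BV en dehors d'un hyperplan}, C. R. Math. Acad. Sci. Paris \textbf{337} (2003), 249--252.

\bibitem[Eli87]{Eli87} Y. Eliashberg, \emph{A theorem on the structure of wave fronts and its application in symplectic topology}, Funct. Anal. Appl. \textbf{21} (1987), 227--232.

\bibitem[GS22]{GS22} V. Giri and M. Sorella, \emph{Non-uniqueness of integral curves for autonomous Hamiltonian vector fields}, Differential Integral Equations \textbf{35} (2022), 411--436.

\bibitem[Gro85]{Gro85} M. Gromov, \emph{Pseudo holomorphic curves in symplectic manifolds}, Invent. Math. \textbf{82} (1985), 307--347.

\bibitem[Gro86]{Gro86} M. Gromov, \emph{Partial differential relations}, Springer, 1986.

\bibitem[Kat73]{Kat73} A. Katok, \emph{Ergodic perturbations of degenerate integrable Hamiltonian systems}, Math. USSR Izv. \textbf{7} (1973), 535--571.

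\bibitem[LLT26]{LLT26} K. L. Liss, K. Luan and C. Tan, \emph{Sharpness of the Osgood threshold for anomalous dissipation and non-uniqueness in passive scalar transport}, arXiv:2611.24784.

\bibitem[Mos65]{Mos65} J. Moser, \emph{On the volume elements on a manifold}, Trans. Amer. Math. Soc. \textbf{120} (1965), 286--294.

\bibitem[OM07]{OM07} Y.-G. Oh and S. M\"uller, \emph{The group of Hamiltonian homeomorphisms and $C^0$-symplectic topology}, J. Symplectic Geom. \textbf{5} (2007), 167--219.

\bibitem[OS24]{OS24} E. Opshtein and F. Schlenk, \emph{Liouville polarizations and the rigidity of their Lagrangian skeleta in dimension $4$}, arXiv:2407.09408.

\bibitem[Osg98]{Osg98} W. F. Osgood, \emph{Beweis der Existenz einer L\"osung der Differentialgleichung $dy/dx=f(x,y)$ ohne Hinzunahme der Cauchy--Lipschitz'schen Bedingung}, Monatsh. Math. Phys. \textbf{9} (1898), 331--345.

\bibitem[SSVZ24]{SSVZ24} K. Sackel, A. Song, U. Varolgunes and J. J. Zhu, \emph{On certain quantifications of Gromov's nonsqueezing theorem}, with an appendix by J. Brendel, Geom. Topol. \textbf{28} (2024), 1113--1152.

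\bibitem[Sma59]{Sma59} S. Smale, \emph{Diffeomorphisms of the $2$-sphere}, Proc. Amer. Math. Soc. \textbf{10} (1959), 621--626.

\end{thebibliography}

\end{document}
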